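\documentclass[reqno]{amsart}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cR{{\mathcal R}}
\newcommand\cV{{\mathcal V}}
\newcommand\cW{{\mathcal W}}
\newcommand\dist{\operatorname{dist}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\loc{{\mathrm{loc}}}

\begin{document}

\title[The solvability threshold for the nonlinear heat equation]{The solvability threshold for the nonlinear heat equation in supercritical Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

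\begin{abstract}
We study $u_t=\Delta u+|u|^\alpha u$ on $\R^N$ with initial value in $L^q$, $1<q<\frac{N\alpha}2$. Let $\alpha=\frac4{k-2}$ for an integer $k\ge3$; this covers the quadratic, cubic, quintic and energy-critical equations in all dimensions. We prove that every initial value has a solution, continuous in $L^q$ and bounded for positive times, if and only if $q<\alpha+2$. The same condition characterizes nonuniqueness for the initial value $0$. The main step is the construction of a positive solution of the energy-critical equation with initial value $0$. It consists of infinitely many interacting bubbles issuing from a Cantor set.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the solvability of
\begin{equation}\label{NLH}
u_t=\Delta u+|u|^\alpha u,\qquad u(0)=u_0,
\end{equation}
on $\R^N$, where $\alpha>0$ and $u_0\in L^q(\R^N)$, $1<q<\infty$. By a solution of this problem we mean a function
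\[
u\in C([0,T),L^q(\R^N))\cap L^\infty_\loc((0,T),L^\infty(\R^N))
\]
with $u(0)=u_0$ which satisfies the equation classically for $t>0$. When $\alpha=\frac4{k-2}$ for some integer $k\ge3$, we find all the values of $q$ for which every $u_0$ has a solution. For example, \emph{the equation $u_t=\Delta u+u^3$ is solvable for every $u_0\in L^q(\R^N)$ if and only if $q<4$ or $q\ge N$.}

Let us recall the background. Problem~\eqref{NLH} is locally well posed if $q\ge\frac{N\alpha}2$, see~\cite{W80,BC}. If $q<\frac{N\alpha}2$, some nonnegative initial values have no nonnegative solution~\cite{W80,QS}. Cazenave, Dickstein, Naumkin and Weissler~\cite{CDNW1} discovered that this does not exclude solutions which change sign. Assuming $(N-2)\alpha<4$, they constructed self-similar solutions with initial value $\mu|x|^{-2/\alpha}$ for every $\mu$, and in~\cite{CDNW2} they treated data which coincide with this function near $0$. Whether all of $L^q$ is solvable was left open; see the introductions of~\cite{CDNW2,GHLL}. Indeed, it is noted in~\cite{CDNW2} that no initial value was known to have no solution.

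Uniqueness also fails for $q<\frac{N\alpha}2$. If $(N-2)\alpha<4$, Haraux and Weissler~\cite{HW} found a positive self-similar solution with initial value $0$. They also showed that no such radial solution exists if $(N-2)\alpha\ge4$. In that range, and below the Joseph--Lundgren exponent, nonuniqueness was proved for certain singular initial values by Glogi\'c, Hofmanov\'a, Lange and Luongo~\cite{GHLL}. Torebek~\cite{T} has recently obtained nonuniqueness for bounded data in the limiting case $q=\frac{N\alpha}2=1$.

We can now state our main result.

\begin{theorem}\label{main}
Let $N\ge1$, let $\alpha=\frac4{k-2}$ for an integer $k\ge3$, and let $1<q<\frac{N\alpha}2$.
\begin{enumerate}[{\rm (i)}]
\item If $q<\alpha+2$, then \eqref{NLH} has a global solution for every $u_0\in L^q(\R^N)$, and it has a positive global solution for $u_0=0$.
\item If $q\ge\alpha+2$, then for some $u_0\in L^q(\R^N)$ there is no solution on any time interval, and for $u_0=0$ the only solution is $u=0$.
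\end{enumerate}
\end{theorem}

Part~(ii) has a short proof, valid for all $\alpha>0$. The substance of the theorem is that existence persists all the way up to $\alpha+2$. This is a special case of the following statement.

\begin{theorem}\label{exist}
Let $1\le k\le N$ be integers, and assume
\[
\alpha>0,\qquad (k-2)\alpha\le4,\qquad 1<q<\tfrac{k\alpha}2 .
\]
For every $u_0\in L^q(\R^N)$ there is a global solution of~\eqref{NLH} such that
\begin{equation}\label{bounds}
\|u(t)\|_{L^\infty}\le Ct^{-\frac1\alpha},\qquad \Bigl\|\sup_{t>0}|u(t)|\Bigr\|_{L^q}\le C\|u_0\|_{L^q},
\end{equation}
with $C$ independent of $u_0$. It satisfies the integral equation
\begin{equation}\label{IE}
u(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}|u(s)|^\alpha u(s)\,ds .
\end{equation}
In addition, there is a positive global solution with $u_0=0$.
\end{theorem}

The value $\frac{k\alpha}2$ equals $\alpha+2$ exactly when $(k-2)\alpha=4$. Thus the sharp range depends on the energy-critical equation in dimension $k$, where the Haraux--Weissler solution is not available. It is replaced by the following solution.

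\begin{theorem}\label{cascade}
Let $N\ge3$, $\alpha=\frac4{N-2}$ and $\kappa>0$. There exist a Cantor set $\cC$ contained in a line and a positive classical solution $V$ of the equation on $(0,\infty)\times\R^N$ such that, with $\varrho=\dist(\cdot,\cC)$,
\begin{gather}
|\{\varrho\le r\}|\le Cr^{N-\kappa}\quad\text{for }0<r\le1,\label{dim}\\
V(t,x)\le C_b\,t^{-\frac1\alpha}(1+\sqrt t)^{\frac2\alpha-N}e^{-b\varrho(x)/\sqrt t}\quad\text{for every }b>0 .\label{pulse}
\end{gather}
\end{theorem}

\begin{remark}
\begin{enumerate}[{\rm (i)}]
\item Suppose $(N-2)\alpha>4$ and $2+\frac4\alpha$ is not an integer, and let $k$ be its integer part. We leave the interval $\frac{k\alpha}2\le q<\alpha+2$ undecided.
\item We do not consider $q=1$, nor weak solutions which are singular at positive times.
\end{enumerate}
\end{remark}

We now describe the two ideas of the proof. At the critical exponent, two concentrated positive stationary solutions (bubbles) make each other expand. Each of them is unstable, so one can be made to dissolve at a chosen moment, leaving the other much wider than it was. The survivor is then paired with the survivor of a second pair. At each step the number of bubbles is halved, while their scale is multiplied by a factor $K$ which is as large as we like. Starting this process from infinitely small scales gives $V$, with a Cantor set of dimension $\log2/\log K$.

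The second idea is that a rescaled copy of $\pm V$ creates a prescribed mass near a prescribed point, out of the initial value $0$. We use infinitely many copies to cancel $u_0$, scale by scale, wherever it is too large. We know nothing about the stability of $V$. Each copy is therefore surrounded by smaller ones, which cancel the field around it to high order.

Several ingredients come from earlier work. The observation that a singular solution tolerates perturbations vanishing to high order is taken from~\cite{CDNW2}. Cascades from small to large scales were used for the Navier--Stokes equations in~\cite{CP} to annihilate part of an initial value, and in~\cite{CDP} to branch off from smooth data. The modulation analysis near one bubble is close to that of~\cite{CMR}, and the potential well is that of~\cite{PS}. Laws of motion for interacting bubbles appear in~\cite{CDM,KM}, and a nonlocal law in dimension three appears in~\cite{DMW}.

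The paper is organized in the following way. Section~\ref{sProof} derives Theorems~\ref{main} and~\ref{exist} from Theorem~\ref{cascade} and from a proposition which is proved in Section~\ref{sCancel}. Theorem~\ref{cascade} is proved in Section~\ref{sCascade}, using estimates established in Sections~\ref{sOne} and~\ref{sInter}. Appendix~\ref{sNon} treats the case $q\ge\alpha+2$.

Throughout we write
\[
p=\alpha+1,\quad a=\tfrac2\alpha,\quad f(u)=|u|^\alpha u,\quad \cG g(t)=\int_0^te^{(t-s)\Delta}g(s)\,ds .
\]

\section{Proof of Theorems~\ref{main} and~\ref{exist}}\label{sProof}

A \emph{pulse of dimension $\kappa$} is a positive classical solution $V$ on $(0,\infty)\times\R^N$ which satisfies \eqref{dim}--\eqref{pulse} for some nonempty compact set $\cC$ contained in a hyperplane. We associate with it
\[
P(t,x)=t^{-a/2}(1+\sqrt t)^{a-N}e^{-\varrho(x)/\sqrt t}.
\]
If $q>1$ and $aq<N-\kappa$, it follows from~\eqref{dim} that
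\begin{equation}\label{Pfacts}
\sup_{t>0}P\le C\varrho^{-a}(1+\varrho)^{a-N}\in L^q,\quad \|P(t)\|_{L^1}\le Ct^{\frac{a(q-1)}2},\quad \iint P^p<\infty .
\end{equation}
In particular $V=\cG f(V)$, and $V$ is a solution of~\eqref{NLH} with $u_0=0$. The following result is proved in Section~\ref{sCancel}.

\begin{proposition}\label{transfer}
Let $q>1$. If there is a pulse of dimension $\kappa<N-aq$, then the conclusions of Theorem~\ref{exist} hold.
\end{proposition}

Two elementary facts will serve to verify~\eqref{pulse}. The first concerns large times. If $V\ge0$ solves the equation for $t\ge T>0$, if $V(T)\le C_be^{-b|x|}$ for all $b$, and if $\int_T^\infty\|V\|^\alpha_{L^\infty}dt<\infty$, then
\begin{equation}\label{large}
V(t)\le Ce^{(t-T)\Delta}V(T)\le C_b\,t^{-N/2}e^{-b|x|/\sqrt t}\qquad(t\ge T).
\end{equation}
The second concerns small times.

\begin{lemma}\label{local}
Let $t_0>0$. Suppose that $0\le v\le At^{-a/2}$ and $v_t-\Delta v\le Av/t$ on $(t_0,T]\times\R^N$, and that $v$ vanishes continuously on $\{t_0\}\times B(x_0,r)$. Then $v(t,x_0)\le Ct^{-a/2}e^{-br/\sqrt t}$ for every $b>0$, where $C$ depends only on $N,a,A,b$.
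\end{lemma}

\begin{proof}
Let $\sigma=t^{-1/2}(r-\sqrt{t+|x-x_0|^2})$ and $\Psi=At^{-a/2}e^{b(\sigma_0-\sigma)}$. We have $\sigma_t\le-\frac\sigma{2t}$, $|\nabla\sigma|^2\le\frac1t$ and $|\Delta\sigma|\le\frac Nt$. Hence $\Psi_t-\Delta\Psi\ge A\Psi/t$ on $\{\sigma>\sigma_0\}$ if $\sigma_0$ is large. Elsewhere $\Psi\ge v$. The maximum principle gives $v\le\Psi$.
\end{proof}

\begin{lemma}\label{sub}
If $N\alpha>2$ and $(N-2)\alpha<4$, there is a pulse of dimension $0$.
\end{lemma}

\begin{proof}
In the variables $u=t^{-a/2}v(\log t,x/\sqrt t)$, the equation has a positive radial stationary solution $F$, with $F(y)\le C(1+|y|)^{a-N}e^{-|y|^2/4}$; see~\cite{HW,PTW}. If $0\le\tilde F\le F$ is another one, Green's formula gives $\int F\tilde F(F^\alpha-\tilde F^\alpha)e^{|y|^2/4}=0$, so that $\tilde F$ is $0$ or $F$. For $0<\theta<1$ the function $\theta F$ is a supersolution, so the solution starting from it decreases to $0$.

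Translate this solution in time so that $v(0,0)=F(0)/2$, and let $\theta\uparrow1$. We obtain a nonincreasing solution $0<v\le F$, defined for all times, which tends to $0$ uniformly. The corresponding $V$ satisfies~\eqref{pulse} for $t\le1$, with $\cC=\{0\}$, and $t\|V(t)\|_{L^\infty}^\alpha\to0$ as $t\to\infty$. It follows that $\|V(t)\|_{L^1}\le t^{o(1)}$ and $V(2t)\le Ce^{t\Delta}V(t)\le t^{-N/2+o(1)}$. Thus \eqref{large} applies.
\end{proof}

\begin{lemma}\label{lift}
Let $k<N$ and $k\alpha>2$. If there is a pulse of dimension $\kappa$ on $\R^k$, then there is one of dimension $\kappa+N-k$ on $\R^N$.
\end{lemma}

\begin{proof}
Write $x=(x',x'')\in\R^k\times\R^{N-k}$, and let $\bar V(t,x')$ be the given pulse, with set $\bar\cC$. Let $V_s$ be the solution which equals $\bar V(s,x')1_{\{|x''|<1\}}$ at time $s>0$. Then $0\le V_s\le\bar V$, so $V_s$ converges to a solution $V\le\bar V$ along a sequence $s\to0$. Lemma~\ref{local} applied to $V_s$, together with~\eqref{large}, gives~\eqref{pulse} for $\cC=\bar\cC\times\{|x''|\le1\}$. Applied to $\bar V-V_s$, the same lemma shows that $\bar V-V$ is bounded on $\{x''=0\}$. But $\bar V$ is unbounded, by uniqueness of bounded solutions. Hence $V\not\equiv0$, and so $V>0$.
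\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Fix $0<\kappa<k-aq$. There is a pulse of dimension $\kappa$ on $\R^k$, by Lemma~\ref{sub} if $(k-2)\alpha<4$ and by Theorem~\ref{cascade} if $(k-2)\alpha=4$. We conclude by Lemma~\ref{lift} and Proposition~\ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\frac{k\alpha}2=\alpha+2$, part~(i) is Theorem~\ref{exist} with $\min\{k,N\}$ in place of $k$. Part~(ii) is Proposition~\ref{nonexist}.
\end{proof}

\section{Cancellation of the initial value}\label{sCancel}

In this section we prove Proposition~\ref{transfer}. After a rigid motion and a scaling, we may assume that $\cC\subset\{x_N=0\}$ and $\iint V^p=1$. We may also assume $u_0\ne0$. The parameters
\[
C_1,\ B,\ B',\ \gamma,\ L,\ R,\ C_2,\ \epsilon
\]
are chosen in this order and depend only on $V$ and $q$. Here $\gamma$ and $\epsilon$ are small, the others are large, and $L$ is a power of $2$. Constants $C$ do not depend on $\gamma,L,R,C_2,\epsilon$ unless this is indicated.

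\subsection{Notation and preliminary estimates}

\begin{lemma}\label{conv}
Let $\beta=(N-a)\alpha$, $B\ge a+\beta+1$, $R\ge1$ and $\omega(t)=\min\{t/R^2,1\}^B$. Then, with $C$ independent of $B$ and $R$,
\[
\cG(\omega P^p)\le C(B^{-1}+R^{-\beta})\,\omega Pe^{-\alpha\varrho/\sqrt t},\qquad \iint\omega P^pe^{\varrho/\sqrt t}\le CR^{-\beta}.
\]
\end{lemma}

\begin{proof}
For $s<t$ we have
\[
e^{(t-s)\Delta}e^{-p\varrho/\sqrt s}\le C\Bigl(\frac{1+\sqrt s}{1+\sqrt t}\Bigr)^Ne^{-p\varrho/\sqrt t}.
\]
This follows from $\varrho(y)\ge\varrho(x)-|x-y|$, using in addition $\int e^{-\varrho/(2\sqrt s)}\le C(1+\sqrt s)^N$ when $t\ge\max\{1,4s\}$. Set $\pi(s)=(1+s^{-1/2})^a$. Then
\[
\cG(\omega P^p)\le C\frac{Pe^{-\alpha\varrho/\sqrt t}}{\pi(t)}\int_0^t\omega(s)\pi(s)(1+\sqrt s)^{-\beta}\frac{ds}s .
\]
The last integral is at most $CB^{-1}\omega(t)\pi(t)$ if $t\le R^2$, and at most $CR^{-\beta}$ for $t=\infty$. This proves both estimates.
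\end{proof}

Let $\mathcal M$ be the uncentered maximal operator and $C_q$ its norm on $L^q$. Rubio de Francia's majorant $M=\sum_{i\ge0}(2C_q)^{-i}\mathcal M^i|u_0|$ satisfies
\[
|u_0|\le M,\qquad\|M\|_{L^q}\le2\|u_0\|_{L^q},\qquad\mathcal MM\le CM .
\]
For $n\in\mathbb Z$, let $\ell_n=2^{-n}$, and let $M_n(x)$ be the mean of $M$ on $B(x,\ell_n)$.

Fix a large integer $D$; no constant will depend on it. For $n\le D$, let $(Q_j)_{j\in J_n}$ be the dyadic cubes of side $h_j=\ell_n/L$, and let $z_j$ be their centers. We say that $j$ has level $n$. Put
\[
\theta=\frac{N-aq}{N-a}\in(0,1),\qquad\mathcal B=\epsilon^{-q}\|M\|_{L^q}^q,
\]
and let $\mathcal K$ be the set of real families $m=(m_j)$ such that
\[
|m_j|\le\sqrt\epsilon\,\ell_n^{N-a}\quad(j\in J_n),\qquad\sum_j|m_j|^\theta\le\mathcal B .
\]
For $m\in\mathcal K$ we set $\rho_j=|m_j|^{1/(N-a)}$, so that $\rho_j^{N-aq}=|m_j|^\theta$. Indices with $m_j=0$ are ignored. Define
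\[
V_j(t,x)=\sgn(m_j)\rho_j^{-a}V\Bigl(\frac t{\rho_j^2},\frac{x-z_j}{\rho_j}\Bigr),\qquad\varrho_j=\dist(\cdot,z_j+\rho_j\cC),
\]
together with $\omega_j(t)=\omega(t/\rho_j^2)$ and
\begin{equation}\label{Pj}
P_j=t^{-a/2}(1+\sqrt t/\rho_j)^{a-N}e^{-\varrho_j/\sqrt t}\le|m_j|t^{-N/2}e^{-\varrho_j/\sqrt t}.
\end{equation}
Then $\iint f(V_j)=m_j$. We say that $j$ is \emph{present} at time $t$ if $t\le h_j^2$, and \emph{young} if $t<(R\rho_j)^2$. Since $\rho_j/h_j\to0$ uniformly as $\epsilon\to0$, young indices are present. A prime on a sum or a maximum restricts it to present indices.

The last coordinate of $z_j$ is an odd multiple of $h_j/2$, and $\cC\subset\{x_N=0\}$. Therefore
\begin{equation}\label{sep}
\varrho_i+\varrho_j\ge\tfrac12\min\{h_i,h_j\}\quad(i\ne j),\qquad\text{and so}\qquad{\sum}'e^{-b\varrho_j/\sqrt t}\le C_b\quad(b>0).
\end{equation}

Next we define the size which the solution is allowed to have, away from the pulses, at time $\ell_n^2$:
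\[
\nu_n=\epsilon\ell_n^{-a}\min\Bigl\{1,\ \inf_j\Bigl(\frac{\ell_n}{R\rho_j}\Bigr)^{2B}\Bigl(1+\frac{\varrho_j}{\ell_n}\Bigr)^{B'}\Bigr\},\qquad\mu_n=\min\{M_n,\nu_n\}.
\]
We choose $B'$ so that $(1-2B/B')(N-\kappa)>aq$. For some $\Gamma=\Gamma(N,a,B,B')$,
\begin{equation}\label{temp}
\mu_{n'}(y)\le C2^{\Gamma|n-n'|}(1+|x-y|/\ell_n)^\Gamma\mu_n(x).
\end{equation}
Indeed, this holds for each of the functions defining $\nu_n$. It holds for $M_n$ because the mean of $M$ on a ball is at most $C$ times its essential infimum there. Fix $\Gamma'>N/\theta+p\Gamma$ and let $K_n=\ell_n^{-N}(1+|x|/\ell_n)^{-\Gamma'}$. Then $K_n*\mu_n\le C\mu_n$ and $K_n*\mu_n^p\le C\mu_n^p$.

At level $n$ we cancel the fraction $\chi_n=\min\{1,(M_n/\nu_n-1)_+\}$ of the data. Let $\#_n$ be the number of dyadic cubes of side $\ell_n$ which meet $\{\chi_n>0\}$. On such a cube, either $M\ge c\epsilon\ell_n^{-a}$, or $\varrho_j\le CR\rho_js^{1-2B/B'}$ for some $j$ with $s=\ell_n/(R\rho_j)<1$. We use~\eqref{dim} in the second case, and sum a geometric series in both cases. This gives
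\begin{equation}\label{count}
\sum_n\#_n\ell_n^{N-aq}\le C\epsilon^{-q}\|M\|_{L^q}^q+C_R\sum_j\rho_j^{N-aq}\le C_R\mathcal B .
\end{equation}

Finally, we need to move sources back to time $0$. Fix an even function $\psi\in C_c^\infty$ equal to $1$ on the unit ball, and let $\Psi_n(s)$ have Fourier transform $\psi(\ell_n\xi)e^{s|\xi|^2}$. For a source $S$ supported in $0\le s\le\ell_n^2$, possibly containing a term $\phi(x)\delta_0(s)$, let
\[
\Pi_nS=\int\Psi_n(s)*S(s)\,ds .
\]
By scaling and integration by parts in $\xi$,
\begin{gather}
|\Psi_n|+\ell_n|\nabla\Psi_n|+\ell_n^2|\partial_s\Psi_n|\le CK_n,\label{kernel}\\
|\cG S(t)-e^{t\Delta}\Pi_nS|\le Ce^{-ct/\ell_n^2}K_n*\int|S|\,ds\qquad(t\ge4\ell_n^2).\label{high}
\end{gather}

\subsection{A fixed point}
Let $t_D=\ell_{D+1}^2$, and put $\mu(t,x)=C_2\mu_n(x)$ for $\ell_{n+1}^2<t\le\ell_n^2$. Given $m\in\mathcal K$ and $u\in C([t_D,\infty)\times\R^N)$, we define $E$ for $t>t_D$ by truncating
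\begin{equation}\label{tr1}
f(u)-{\sum}'f(V_j)\qquad\text{at the height}\qquad C_1\Bigl(\mu^p+{\sum}'\omega_jP_j^p\Bigr).
\end{equation}
Here, truncating $\phi$ at the height $h$ means replacing it by $\max\{-h,\min\{\phi,h\}\}$. We set $E=0$ for $t\le t_D$. Split $E=E^*+\sum E_j$ in proportion to the terms of the height. Let $E_n^*$ be the restriction of $E^*$ to $(\ell_{n+1}^2,\ell_n^2]$, and let $g_j=f(V_j)1_{\{t\le h_j^2\}}+E_j$.

Starting from $F_D=(1-\chi_D)u_0$ and $e_{D+1}=0$, we define for $n=D,D-1,\dots$
\[
H_n=\chi_nF_n+e_{n+1},\qquad F_{n-1}=(1-\chi_n)F_n+\Pi_nE_n^*,
\]
and we obtain $e_n$ by truncating
\begin{equation}\label{tr2}
\Pi_n\Bigl(H_n\delta_0+\sum_{j\in J_n}g_j\Bigr)\qquad\text{at the height}\qquad\gamma K_n*|H_n| .
\end{equation}
Thus $H_n$ is the part of the data to be cancelled at level $n$, and $e_n$ is the error made in cancelling it. Finally, set
\[
\tilde m_j=-\int_{Q_j}H_n\quad(j\in J_n),\qquad\tilde u=e^{t\Delta}F_D+\cG\Bigl(E^*+\sum_jg_j\Bigr).
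\]

\begin{lemma}
The map $(m,u)\mapsto(\tilde m,\tilde u)$ has a fixed point. Moreover,
\begin{equation}\label{FH}
K_n*(|F_n|+|H_n|)\le C\mu_n,\qquad|\tilde m_j|\le C\ell_n^N\mu_n(z_j)\quad(j\in J_n).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\Pi_nE_n^*|\le CC_2^p\ell_n^2\mu_n^p$ and $\mu_n\le\min\{CM,\epsilon\ell_n^{-a}\}$. Hence, for small $\epsilon$,
\[
|\Pi_nE^*_n|\le\mu_n,\qquad\sum_n|\Pi_nE_n^*|\le CC_2^p\epsilon^\alpha M\le M .
\]
In particular $|F_n|\le2M$. If a cube $Q$ of side $\ell_n$ meets $\{\chi_n<1\}$, then $\int_QM\le C\ell_n^N\inf_Q\mu_n$. The bound for $F_n$ in~\eqref{FH} follows. The bound for $H_n$ follows by induction if $\gamma$ is small, and it implies the bound for $\tilde m_j$.

Let $\sigma_n=\sum_Q(\int_Q|H_n|)^\theta$, where $Q$ runs over the dyadic cubes of side $\ell_n$. Since $\theta<1$ and $\theta\Gamma'>N$,
\[
\sigma_n\le C\epsilon^\theta\#_n\ell_n^{N-aq}+C\gamma^\theta\sigma_{n+1}.
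\]
We choose $C\gamma^\theta\le\frac12$. By~\eqref{count}, $\sum|\tilde m_j|^\theta\le L^N\sum\sigma_n\le C_{L,R}\epsilon^\theta\mathcal B$. Hence $\tilde m\in\mathcal K$ for small $\epsilon$.

Give $\mathcal K$ the product topology. It is compact, and it is convex in the coordinates $\sgn(m_j)|m_j|^\theta$. For $u$ we use locally uniform convergence. The set of centers $z_j$ is locally finite, $\sum|m_j|$ is bounded, and $f(V_j)$ depends continuously on $m_j$ in $L^1$. So the map is continuous, by dominated convergence. The source in $\tilde u$ is bounded in $L^1$ for $t\le t_D/2$ and in $L^\infty$ afterwards, so the functions $\tilde u$ form a precompact set. The Schauder--Tychonoff theorem applies.
\end{proof}

\subsection{Removal of the truncations}
From now on, $(m,u)$ is a fixed point.

\begin{lemma}
The truncation~\eqref{tr2} has no effect, and for $t>t_D$,
\begin{equation}\label{field}
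\Bigl|u-{\sum}'V_j\Bigr|\le\Theta:=\mu+{\max}'\,\omega_jP_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $j\in J_n$. For $s\le h_j^2$ we have $|y-z_j|\le h_j(1+\varrho_j(y)/\sqrt s)$. We deduce from~\eqref{kernel}, \eqref{pulse} and Lemma~\ref{conv} that
\begin{align*}
|\Pi_ng_j-m_j\Psi_n(0,\cdot-z_j)|&\le C(L^{-1}+R^{-\beta})|m_j|K_n(\cdot-z_j),\\
|\Pi_n(1_{Q_j}H_n\delta_0)+m_j\Psi_n(0,\cdot-z_j)|&\le CL^{-1}K_n*|1_{Q_j}H_n| .
\end{align*}
The term $R^{-\beta}$ accounts for $E_j$ and for the mass of $f(V_j)$ after time $h_j^2$. Since $|m_j|K_n(\cdot-z_j)\le CK_n*|1_{Q_j}H_n|$, the first assertion holds if $L$ and $R$ are large.

Let $S_n=H_n\delta_0+\sum_{J_n}g_j+E_n^*$. The same estimates give $K_n*\int|S_n|\le C\mu_n$. By the first assertion,
\[
F_{n-1}+e_n=F_n+e_{n+1}-H_n+\Pi_nS_n .
\]
Let $\ell_{n+1}^2<t\le\ell_n^2$ and $n'=\min\{n+1,D\}$. Summing this identity over the levels above $n'$, we find
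\begin{multline*}
u(t)=e^{t\Delta}(F_{n'}+e_{n'+1})+\sum_{l>n'}(\cG S_l-e^{t\Delta}\Pi_lS_l)\\
+\cG(E_n^*+E_{n+1}^*)+\sum_{l\le n'}\sum_{j\in J_l}\cG g_j .
\end{multline*}
The first three terms are bounded by $C\mu_n$, by \eqref{FH}, \eqref{high} and~\eqref{temp}. In the last sum, an index which is not present has a level $l$ with $\ell_{n+1}\le\ell_l\le L\ell_n$, and $|\cG g_j|\le CP_j$. By \eqref{Pj} and~\eqref{FH}, these indices contribute at most $C_L\mu_n$. We choose $C_2$ so that all the terms considered so far add up to at most $\mu$.

For a present index, $\cG g_j=V_j+\cG E_j$. Lemma~\ref{conv} and~\eqref{sep} give
\[
{\sum}'|\cG E_j|\le CC_1(B^{-1}+R^{-\beta})\,{\max}'\,\omega_jP_j ,
\]
where $C$ depends only on $V$. This proves~\eqref{field} if $B$ and $R$ are large.
\end{proof}

\begin{lemma}
The truncation~\eqref{tr1} has no effect.
\end{lemma}

\begin{proof}
We first show that a young pulse is shielded from everything else: if $i$ is young and $j\ne i$ is present, then
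\begin{equation}\label{shield}
\mu+P_j\le\omega_iP_ie^{2\varrho_i/\sqrt t}.
\end{equation}
Since $i$ is young, $t^{-a/2}\le C_RP_ie^{\varrho_i/\sqrt t}$. If $\ell_{n+1}^2<t\le\ell_n^2$, the definition of $\nu_n$ gives
\[
\mu_n\le C\epsilon\,\omega_it^{-a/2}e^{\varrho_i/(2\sqrt t)} .
\]
If $h_j\ge h_i$, then by~\eqref{sep}
\[
P_j\le t^{-a/2}e^{(\varrho_i-h_i/2)/\sqrt t}\le C(R\rho_i/h_i)^{2B}\omega_it^{-a/2}e^{\varrho_i/\sqrt t}.
\]
If $h_j<h_i$, then $\varrho_j\ge\frac12\varrho_j+\frac14h_j-\frac12\varrho_i$. The first two terms absorb all powers of $\varrho_j/\sqrt t$ and $h_j/\sqrt t$, so that \eqref{Pj}, \eqref{FH} and~\eqref{temp} give $P_j\le C_L\mu_ne^{\varrho_i/(2\sqrt t)}$. These bounds imply~\eqref{shield} for small $\epsilon$.

In the rest of this proof $C$ depends only on $V$. Fix $(t,x)$, and set $\hat P_j=P_je^{-a\varrho_j/\sqrt t}$, so that $|V_j|\le C\hat P_je^{-\varrho_j/\sqrt t}$. By~\eqref{sep}, the sum of $|V_j|$ over the present indices which are not young is at most $C\Theta$. If no index is young, then $|f(u)-\sum'f(V_j)|\le C\Theta^p$.

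Otherwise, let $i$ maximize $\hat P_i$ among the young indices, and let $U$ be the sum of $|V_j|$ over the other young indices. By \eqref{sep}, \eqref{shield} and~\eqref{field},
\[
U\le C\hat P_i,\qquad U+\Theta\le C\omega_iP_ie^{2\varrho_i/\sqrt t},\qquad|u-V_i|\le U+C\Theta .
\]
Since $a\alpha=2$, it follows that
\[
\Bigl|f(u)-{\sum}'f(V_j)\Bigr|\le C\hat P_i^\alpha(U+\Theta)+C\Theta^p\le C\Bigl(\mu^p+{\sum}'\omega_jP_j^p\Bigr).
\]
We take for $C_1$ the last constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
We have obtained a solution $u_D$ of the equation for $t>t_D$, with $|u_D|\le C(\mu+\max P_j)$. By~\eqref{Pfacts} and the bound $\sum\rho_j^{N-aq}\le\mathcal B$, it satisfies~\eqref{bounds} on $t>t_D$, uniformly in $D$. Moreover,
\[
\|u_D(t_D)-e^{t_D\Delta}F_D\|_{L^1}\le\sum_j\|V_j(t_D)\|_{L^1}\le C\mathcal B\,t_D^{a(q-1)/2},
\]
and $F_D\to u_0$ in $L^q$, because $|\{\chi_D>0\}|\le C_R\mathcal B\ell_D^{aq}$. A subsequence of $u_D$ converges locally uniformly to a classical solution $u$ on $(0,\infty)\times\R^N$, which satisfies~\eqref{bounds} by Fatou's lemma.

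Fix $0<\sigma<1$ with $1+\alpha\sigma\le q$. By~\eqref{bounds}, the norm of $f(u_D(s))$ in $L^{q/(1+\alpha\sigma)}$ is $O(s^{\sigma-1})$, uniformly in $D$. We may therefore pass to the limit in Duhamel's formula, which gives~\eqref{IE}. In particular $u(t)\to u_0$ in $L^1_\loc$. Since $\sup_t|u|\in L^q$, we conclude that $u\in C([0,\infty),L^q)$. The positive solution with initial value $0$ is $V$ itself.
\end{proof}

\section{The cascade}\label{sCascade}

In Sections~\ref{sCascade}--\ref{sInter} we assume $N\ge3$ and $\alpha=\frac4{N-2}$, so that $a=\frac{N-2}2$. The notation of Section~\ref{sCancel} is no longer in force.

\subsection{Bubbles}
We write $\|w\|=\|\nabla w\|_{L^2}$, $w_{\lambda,\xi}=\lambda^{-a}w(\frac{\cdot-\xi}\lambda)$, $\Lambda w=y\cdot\nabla w+aw$, and
\[
\cE(w)=\tfrac12|\nabla w|^2-\tfrac1{p+1}|w|^{p+1},\qquad E(w)=\int\cE(w),\qquad I(w)=\int|w|^{p+1}.
\]
The stationary solution $W=(1+\frac{|y|^2}{N(N-2)})^{-a}$ is extremal for Sobolev's inequality. With $I_0=I(W)$ and $E_0=E(W)$, this inequality reads $I_0^{2/N}\|w\|_{L^{p+1}}^2\le\|w\|^2$.

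We recall the nondegeneracy of $W$, see~\cite{BE}. The operator $\cL=-\Delta-pW^\alpha$ has exactly one negative eigenvalue $-\mu$. Its normalized eigenfunction $Y_0$ is positive, radial and exponentially decaying. The kernel of $\cL$ in $\dot H^1$ is spanned by $\Lambda W,\partial_1W,\dots,\partial_NW$. Fix $Z_0,\dots,Z_N\in C_c^\infty$ biorthogonal to this basis and orthogonal to $Y_0$. If $\langle\varepsilon,Z_i\rangle=0$ for all $i$, then
\begin{equation}\label{coer}
\|\varepsilon\|\le C_N\|\cL\varepsilon\|_{\dot H^{-1}},\qquad\langle\cL\varepsilon,\varepsilon\rangle\ge c_N\|\varepsilon\|^2-C_N\langle\varepsilon,Y_0\rangle^2 .
\end{equation}
Constants $C_N,c_N$ depend only on $N$. Fix a smooth radial cut-off $\chi$, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. Let $Y=Y_0\chi(\cdot/R_N)$, where $R_N$ is so large that $Y-Y_0$ and $\cL Y+\mu Y$ (in $\dot H^{-1}$) and $\langle\Lambda W,Y\rangle$ are sufficiently small. Then fix a small $\delta=\delta(N)>0$.

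We call $w$ a \emph{bubble} if
\[
w=(W+\varepsilon)_{\lambda,\xi},\qquad\langle\varepsilon,Z_i\rangle=0\quad(0\le i\le N),\qquad\|\varepsilon\|\le\sqrt\delta .
\]
By the implicit function theorem, this decomposition is unique and depends in a $C^1$ way on $w$. The \emph{unstable coordinate} is $z=\langle\varepsilon,Y\rangle$.

\subsection{Controlled solutions}
We choose $K$ large, with $\log2/\log K\le\kappa$, and then $\eta$ small. Let
\begin{align*}
&H=K^{1/2},\quad T=K^{1/10}&&\text{if }N=3,\\
&H=10,\quad T=K^{2a-1}T_\eta&&\text{if }N\ge4,
\end{align*}
where $T_\eta=\log(1/\eta)$ if $N=4$ and $T_\eta=\eta^{4-N}$ if $N\ge5$. Note that $\eta^{2a}T\to0$ as $\eta\to0$. Let $A=C_NH^a$ with $C_N$ large, and
\[
d_n=K^{-n},\qquad t_n=Td_n^2,\qquad X_0=\{0\},\qquad X_n=X_{n-1}\cup(X_{n-1}+d_ne_1).
\]
The closure $\cC$ of $\bigcup X_n$ satisfies~\eqref{dim}. \emph{Stage $n$} is the time interval $(t_{n+1},t_n]$. For $n\ge1$ and $x'\in X_{n-1}$, we call $x=x'+d_ne_1$ a \emph{driver} of stage $n$, and $x'$ its \emph{survivor}.

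Fix $D\ge1$. For $\theta\in[-\frac\delta2,\frac\delta2]^{X_D}$, let $u\ge0$ be the maximal solution with
\[
u(t_{D+1})=\sum_{x\in X_D}\chi\Bigl(\frac{2(\cdot-x)}{d_D}\Bigr)(W+\theta_xY_0)_{\eta d_{D+1},x}.
\]
We count the time $t_{D+1}$ as part of stage $D$. During stage $n$ we put $w_x=\chi(\frac{\cdot-x}{d_n})u$ for $x\in X_n$.

\begin{definition}
The solution $u$ is \emph{controlled up to} $t^*\le T$ if the following hold on $[t_{D+1},t^*]$, where $n$ denotes the current stage.
\begin{enumerate}[{\rm (C1)}]
\item For each $x\in X_D$, the function $w_x$ is a bubble with $|z_x|\le\delta$ and
\[
K^{-4}\le\frac{\lambda_x}{\eta d_n}\le H,\qquad|\xi_x-x|\le\sqrt\eta\,d_n,
\]
up to the first time $\tau_x$ at which $z_x=-\delta$. If there is no such time, then $\tau_x=\infty$. We say that $x$ is \emph{alive} for $t\le\tau_x$.
\item No driver of stage $n'$ is alive after time $\frac34t_{n'}$, for any $n'$.
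\item For $x\in X_n$ we have $u+d_n|\nabla u|\le A\eta^ad_n^{-a}$ on $\{\frac{d_n}8\le|y-x|\le\frac{d_n}4\}$, and $\int_{B(x,d_n/4)}u\le A\eta^ad_n^{N-a}$.
\item Define the \emph{clock} of a driver $x$ of stage $n'$, with survivor $x'$, by
\[
c_x(t)=\max_{s\le\min\{t,\tau_{x'}\}}\frac{\lambda_{x'}(s)}{\eta d_{n'}},
\]
and let $c_0(t)=8t/T$. Then $c_x\le2$ while $x$ is alive, and $c_x(\tau_x)\ge1$ if $\tau_x<t^*$.
\end{enumerate}
\end{definition}

Thus each driver has to die while its clock is between $1$ and $2$. Since $H<K$, the clock of a driver is less than $1$ before its own stage, and so is $c_0$ before stage $0$. Hence all points of $X_n$ are alive when stage $n$ begins, and no survivor dies during this stage before $t^*$.

The following a priori estimate is proved in Sections~\ref{sOne} and~\ref{sInter}.

\begin{proposition}\label{apriori}
Let $K$ be large and then $\eta$ small, independently of $D$ and $\theta$. Suppose $u$ is controlled up to $t^*$.
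\begin{enumerate}[{\rm (i)}]
\item Conditions {\rm(C1)--(C3)} hold with $\sqrt\delta,\ K^{-4},\ H,\ \sqrt\eta,\ \frac34,\ A$ replaced by $\frac12\sqrt\delta,\ 2K^{-4},\ \frac12H,\ \frac12\sqrt\eta,\ \frac23,\ \frac12A$. If $t^*=t_n$ with $n\ge1$, the improved conditions of stage $n-1$ also hold at time $t^*$.
\item If $x$ is alive and $|z_x|\ge\delta/4$, then $\lambda_x^2z_x'/z_x\ge\mu/2$.
\item $u\le C(K,\eta)\,t^{-a/2}$. If $t^*=T$, then $u(T,y)\le C(K)\eta^a(1+|y|)^{-3a/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{cascade}]
We first find $\theta$ such that $u$ is controlled up to $T$. For $x\in X_D$, define two sets of parameters:
\begin{itemize}
\item $\theta\in F_x^+$ if $u$ is controlled up to some $t^*\le\tau_x$ with $z_x(t^*)=\delta$ or $c_x(t^*)=2$;
\item $\theta\in F_x^-$ if $u$ is controlled up to $t^*=\tau_x$ and $c_x(\tau_x)\le1$.
\end{itemize}
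These sets are closed. Indeed, (iii) gives continuous dependence up to $t^*$, and the times $\tau_x$ pass to the limit because $z_x$ crosses $-\delta$ transversally by~(ii). Moreover $F_x^+\cap F_x^-=\emptyset$, because $c_x$ is nondecreasing and, by~(ii), control is lost immediately after $z_x=\delta$.

On the face $\{\theta_x=\frac\delta2\}$ the coordinate $z_x$ stays positive, so this face does not meet $F_x^-$. On the face $\{\theta_x=-\frac\delta2\}$ it stays negative, and $x$ lives for a time at most $C_N(\eta d_{D+1})^2$. During this time all scales remain below $C_N\eta d_{D+1}$, by~\eqref{mod} below. So $c_x<1$, and this face does not meet $F_x^+$. We apply the Poincar\'e--Miranda theorem to the functions
\[
\dist\bigl(\theta,F_x^-\cup\{\theta_x=-\tfrac\delta2\}\bigr)-\dist\bigl(\theta,F_x^+\cup\{\theta_x=\tfrac\delta2\}\bigr),\qquad x\in X_D .
\]
Their common zero $\theta$ belongs to none of the sets $F_x^\pm$. For this $\theta$, the set of times up to which $u$ is controlled contains $t_{D+1}$. It is closed by~(iii), and it is open in $[t_{D+1},T]$ by~(i) and the choice of $\theta$. Hence it contains $T$.

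Now let $D\to\infty$. By~(iii), a subsequence converges to a solution $V\ge0$ on $(0,T]\times\R^N$. It is not zero, since the point $0$ is alive at time $T/8$, and so it is positive. Lemma~\ref{local} gives~\eqref{pulse} for $t\le T$. By~(iii),
\[
J(t):=\alpha\int_0^t\|e^{s\Delta}V(T)\|_{L^\infty}^\alpha ds\le C\eta^2\le\tfrac12 .
\]
Therefore $(1-J(t))^{-1/\alpha}e^{t\Delta}V(T)$ is a global supersolution, as in~\cite{W81}. Thus $V$ is global, and \eqref{large} completes the proof.
\end{proof}

\section{Estimates near one point}\label{sOne}

In this section and the next, $u$ is controlled up to $t^*$, and all times are at most $t^*$. When we consider stage $n$, we rescale $u$ so that $d_n=1$. The stage is then $(T/K^2,T]$. Constants $C,c$ may depend on $\delta$ and $K$, but not on $\eta,D,n,\theta$. Except in expansions in $\varepsilon$, the symbol $o$ refers to $\eta\to0$.

\begin{lemma}\label{outer}
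Let $\beta=\frac{3a}2$ and $\Psi(y)=\sum_{x\in X_n}|y-x|^{-\beta}$. During stage $n$, on the set where $\dist(y,X_n)\ge\frac18$,
\[
u\le A\eta^a\Psi\qquad\text{and}\qquad\Psi^p\le C\dist(y,X_n)^{-\beta-2}.
\]
\end{lemma}

\begin{proof}
A ball of radius $r\ge\frac18$ contains at most $Cr^{\log2/\log K}$ points of $X_n$. Since $\alpha\beta=3$, this gives the second inequality for large $K$. As $-\Delta|y|^{-\beta}=\beta(2a-\beta)|y|^{-\beta-2}$, the function $A\eta^a\Psi$ is a supersolution on this set for small $\eta$. It dominates $u$ on the boundary, by~(C3). It also dominates $u$ at the beginning of the stage: either $u$ vanishes there, or the bound from the preceding stage gives $u\le2^{1+\beta}K^{-a/2}A\eta^a\Psi$.
\end{proof}

Fix $x\in X_n$ and take it as the origin. By~(C3), $w=\chi u$ satisfies
\[
w_t=\cR+e,\qquad\cR:=\Delta w+w^p,
\]
where $e=0$ on $B_{1/8}$, and $|e|+w+|\nabla w|\le C\eta^a$ outside $B_{1/8}$. We have
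\begin{equation}\label{dens}
\partial_t\cE(w)=\operatorname{div}(w_t\nabla w)-w_t\cR,\qquad E(w)'\le-\tfrac12\|\cR\|_{L^2}^2+C\eta^{2a}.
\end{equation}

We shall use the following standard regularity estimate. Suppose the norm of $u(s)$ in $L^{p+1}(B(y,\rho))$ is smaller than a dimensional constant for $t-\rho^2\le s\le t$. Then
\begin{equation}\label{ereg}
u(t,y)+\rho|\nabla u(t,y)|\le C_N\rho^{-N}\sup_s\|u(s)\|_{L^1(B(y,\rho))}.
\end{equation}
This follows from Moser's iteration, since the potential $u^\alpha$ is small in $L^{N/2}$. If the time interval is shorter, and initially $u\le b\le\rho^{-a}$ on the ball, then the bound for $u$ holds with $C_Nb$ added.

\begin{lemma}\label{one}
The life of $x$ consists of a \emph{quiet phase} followed by an \emph{ejection}, either of which may be empty, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item In the quiet phase, $\|\varepsilon\|\le C\eta^a$,
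\[
\int w^p=\lambda^a\int W^p+o(\eta^a),\qquad\int_s^t\|\cR\|_{L^2}^2\le C\eta^{2a}(1+t-s).
\]
\item During the ejection, $\|\varepsilon\|\le C_N|z|$ and $\frac\mu2\le\lambda^2z'/z\le2\mu$. The ejection lasts at most $C\eta^2\log(1/\eta)$. It changes $\xi$ by $O(\eta)$, and $\lambda$ by a factor in $[0.9,1.1]$.
\item After the quiet phase, including after $\tau_x$, the integral of $\int w^p$ over any time interval of length at most $1$ is $o(\eta^a)$.
\item Throughout the stage, $w\le C\eta^{-a}$, and $w\le C\eta^a$ outside $B_{1/20}$. For $t\ge\tau_x+2$ we have $w+|\nabla w|\le C\eta^a$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction over the stages, assuming that at the beginning of the stage
\begin{equation}\label{ind}
E(w_x)\le E_0+C_*\eta^{2a}\qquad\text{for all }x\in X_n .
\end{equation}
At time $t_{D+1}$ this holds for large $C_*$, because $\varepsilon=\theta_xY_0+O(\eta^a)$ and $\langle\cL Y_0,Y_0\rangle<0$. The constant $C_*$ is fixed in Step~5, and $\eta$ is chosen afterwards.

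\emph{Step 1: while $x$ is alive.} In the variable $(y-\xi)/\lambda$, the residual $\cR$ becomes $-\cL\varepsilon+o(\|\varepsilon\|)$ in $\dot H^{-1}$. Since $\cR$ is supported in $B_{1/4}$, \eqref{coer} gives
\[
|E-E_0|\le C_N\|\varepsilon\|^2\le C_N\|\cR\|_{L^2}^2,\qquad E-E_0\ge c_N\|\varepsilon\|^2-C_Nz^2 .
\]
Together with~\eqref{dens}, this yields
\begin{equation}\label{gron}
(E-E_0)'\le-c_N(E-E_0)+C\eta^{2a}.
\end{equation}
Hence $E\le E_0+C\eta^{2a}$ and $\|\varepsilon\|\le C_N|z|+C\eta^a$. Next we test the equation against the rescaled functions $Z_i$ and $Y$, whose supports do not meet that of $e$. We obtain
\begin{equation}\label{mod}
\lambda(|\lambda'|+|\xi'|)\le C_N\|\varepsilon\|,\qquad|\lambda^2z'-\mu z|\le\gamma\|\varepsilon\|,\qquad\lambda\|\cR\|_{L^2}\ge\mu|z|-\gamma\|\varepsilon\|,
\end{equation}
where $\gamma$ is as small as we wish, by the choice of $Y$ and $\delta$.

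Let the quiet phase be the set of times at which $|z|\le C'\eta^a$, with $C'$ large. When $|z|\ge C'\eta^a$ we have $\|\varepsilon\|\le C_N|z|$, so $|z|$ grows exponentially in the time $\int\lambda^{-2}dt$ and cannot return. Moreover $\int\lambda^{-2}\|\varepsilon\|\,dt\le C_N\delta$ over the ejection. This proves~(ii).

In the quiet phase $\|\varepsilon\|\le C\eta^a$ and $|E-E_0|\le C\eta^{2a}$, so the bound for $\cR$ follows from~\eqref{dens}. The formula for $\int w^p$ follows from H\"older's inequality, because $W_{\lambda,\xi}^\alpha\to0$ in $L^{2N/(N+2)}(B_1)$. This proves~(i).

\emph{Step 2: after $\tau=\tau_x$.} By \eqref{dens} and~\eqref{mod}, the energy drops by $c_N\delta^2$ while $z$ passes from $-\frac34\delta$ to $-\delta$. Hence at time $\tau$ we have $E\le E_0-c_N\delta^2$ and $\langle\cL\varepsilon,\varepsilon\rangle\le0$. Choose $\sigma$ with $\langle\varepsilon+\sigma W,Y_0\rangle=0$; then $\sigma\ge c_N\delta$. Since $\cL W=-\alpha W^p$,
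\[
0\le\langle\cL(\varepsilon+\sigma W),\varepsilon+\sigma W\rangle\le-2\alpha\sigma\langle W^p,\varepsilon\rangle-\alpha\sigma^2I_0 .
\]
Thus $\langle W^p,\varepsilon\rangle\le-c_N\delta$, and so $I(w(\tau))<I_0$.

For the rest of the stage $E\le E_0-c$, because $\eta^{2a}T\to0$. By Sobolev's inequality $E\ge\frac12I_0^{2/N}I^{2/(p+1)}-\frac I{p+1}$, and the right side equals $E_0$ at $I=I_0$. Therefore, for $t\ge\tau$,
\begin{equation}\label{well}
I(w)\le I_0-c,\qquad I(w)\le(1-c)\|w\|^2,\qquad\|w\|^2\le NE(w).
\end{equation}

\emph{Step 3: proof of {\rm(iii)}.} Let $r=\frac{N+2}N$, $\omega=\eta^2\log(1/\eta)+\eta^{2a}$, and $y_s=\int w^s$. When the ejection begins, $y_2\le C\omega$ and $y_r\le C\eta^{ar}$, by~(i) or by the form of $u(t_{D+1})$. If it began in the preceding stage, these bounds hold at the start of the present one by the estimates below for that stage; an ejection meets at most two stages.

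During the ejection $y_2'\le C$. After $\tau$, \eqref{well} gives $y_2'+c\|w\|^2\le C\eta^{2a}$. With Poincar\'e's inequality we obtain, after the quiet phase,
\begin{equation}\label{L2}
y_2\le C\omega,\qquad\int_s^t\|w\|^2\le C\omega+C\eta^{2a}(t-s).
\end{equation}
Now multiply the equation by $w^{r-1}$. Since $r(p+1)/2=p$, Sobolev's inequality gives
\[
y_r'+c_N\|w\|_{L^p}^r\le r\int w^{\alpha+r}+C\eta^{ar}.
\]
Splitting the integral at the level $w=b$, we find
\[
\int w^{\alpha+r}\le(b^\alpha y_2)^{2/N}\|w\|_{L^p}^r+b^{r-2}I(w).
\]
We choose $b^\alpha=c/\omega$ with $c$ small. Then
\[
y_r'+c\|w\|_{L^p}^r\le C\eta^{ar}+C\omega^{a^2/N}\|w\|^2 .
\]
We have $\omega^{1+a^2/N}\le C\eta^{ar}$. Indeed $2+2a^2/N-ar=4/N$, which settles $N\ge4$; for $N=3$ the two exponents of $\eta$ are $\frac{13}{12}$ and $\frac56$. Since $y_r\le C\|w\|_{L^p}^r$, Gronwall's lemma and~\eqref{L2} show that $y_r$, and the integral of $\|w\|_{L^p}^r$ over unit time intervals, are $O(\eta^{ar})$. As $1<r<p$ and $\|w\|_{L^p}\le C$, this proves~(iii).

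\emph{Step 4: proof of {\rm(iv)}.} At the beginning of the stage $u\le C\eta^{-a}$, and $w\le C\eta^a$ outside $B_{1/100}$. This follows from the preceding stage and Lemma~\ref{outer}, or from the form of $u(t_{D+1})$.

While $x$ is alive, $w$ is small in $L^{p+1}$ outside $B_{1/100}$. We claim that this persists after $\tau$. Let $\zeta$ be a cut-off which vanishes on $B_{1/200}$ and equals $1$ outside $B_{1/100}$. By~\eqref{dens}, $\frac d{dt}\int\zeta^2\cE\le C\|w\|^2+C\eta^{2a}$. So $\int\zeta^2\cE\le C_N\delta^2+o(1)$ for $t\ge\tau$, by~\eqref{L2}. On the other hand, $I(w)\le I_0$ implies $\int\zeta^2w^{p+1}\le\|\zeta w\|^2$, and hence $\|\zeta w\|^2\le N\int\zeta^2\cE+o(1)$. This proves the claim.

Furthermore, by~\eqref{L2} there is a time in $[\tau,\tau+1]$ at which $\|w\|=o(1)$. This remains true afterwards, by \eqref{dens} and~\eqref{well}. The two bounds of order $\eta^a$ in~(iv) now follow from~\eqref{ereg} and~(C3), with constants which do not depend on $C_*$.

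While $x$ is alive, \eqref{ereg} with $\rho=c\eta$ gives $w\le M:=C\eta^{-a}$. For $i\ge0$, let $s_i$ be the first time after $\tau$ at which $\max w=2^iM$. By the maximum principle $s_{i+1}-s_i\ge c(2^iM)^{-\alpha}$. We claim that $\int_{s_i}^{s_{i+1}}\|\cR\|_{L^2}^2\ge c$ for small $\eta$. Otherwise, rescaling around a maximum point at time $s_{i+1}$, we obtain in the limit a nonzero stationary solution $U\in\dot H^1$ with $I(U)<I_0$. This contradicts Sobolev's inequality. Since $0\le E\le E_0$ after $\tau$, the number of times $s_i$ is bounded. This proves~(iv).

\emph{Step 5: the next stage.} Let $x$ be a survivor. By (C2), (C3), (iv) and Lemma~\ref{outer}, at time $T$ we have $u+|\nabla u|\le C\eta^a$ on $\{\frac18\le|y|\le\frac K4\}$. Enlarging the cut-off therefore leaves $\lambda,\xi,z$ unchanged, and changes $\varepsilon$ by $O(\eta^a)$ and $E$ by $O(\eta^{2a})$. By~\eqref{gron}, the next stage begins with
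\[
E-E_0\le(e^{-c_N}C_*+C)\eta^{2a},
\]
where $C$ does not depend on $C_*$. Thus \eqref{ind} is preserved if $C_*$ is large.
\end{proof}

Lemmas~\ref{outer} and~\ref{one} give parts~(ii) and~(iii) of Proposition~\ref{apriori}, and the improved bound for $\|\varepsilon\|$. They also show that a survivor is quiet, except possibly within a time $o(1)$ of $t^*$.

\section{Interaction between the bubbles}\label{sInter}

In this section we complete the proof of Proposition~\ref{apriori}~(i). We treat in turn the field, the positions and the scales. For the scales, the cases $N\ge4$ and $N=3$ are considered separately.

\subsection{The field}\label{sField}
We apply Duhamel's formula from time $t_{D+1}$, in the units of stage $n$. Let $m\ge0$, $d=K^{-m}$ and $x'\in X_{n+m}$. Lemmas~\ref{outer} and~\ref{one} give two bounds for the source $u^p$ during stage $n+m$.
\begin{itemize}
\item Its mass in $B(x',d/20)$ over a time interval of length $d^2$ is at most $C_NH^a\eta^ad^{a+2}$.
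\item Outside these balls, it is at most $C\eta^{ap}d^{a/2}\sum_{x'}|y-x'|^{-\beta-2}$.
\end{itemize}
At distance $r\ge\frac1{10}$ from $x'$, the corresponding contributions to $u+|\nabla u|$ are at most
\[
C_NH^a\eta^ad^ar^{-2a}\qquad\text{and}\qquad C\eta^{ap}d^{a/2}r^{-\beta}.
\]
Here we used $2<\beta+2<N$. The initial bump at $x'$ obeys the first bound. The same bounds, with $1+r$ in place of $r$, hold for integrals over unit balls at any distance $r\ge0$.

Each point of $X_n$ has $2^m$ points of $X_{n+m}$ within distance $2/K$. Moreover, apart from its partner, a point of $X_n$ sees
\begin{equation}\label{far}
\text{for each $i\ge1$, at most $2^i$ points of $X_n$, at distance at least $K^i/2$.}
\end{equation}
The sums therefore converge, and the total is $(C_NH^a+o(1))\eta^a$. This improves~(C3), also at the beginning of a stage.

The same estimates give two further facts. Only the quiet phases and the initial bumps contribute to the limit of $\eta^{-a}u$ in $L^1_\loc$. And the contribution to $\eta^{-a}u(t)$ of the times before $t-S$ tends to $0$ uniformly as $S\to\infty$.

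\subsection{The positions}
We again take $x$ as the origin, and set
\[
\mathcal X=\int y\,\cE(w),\qquad\cV=\int\Bigl(\frac{|y|^2}2\cE(w)-\frac a2w^2\Bigr).
\]
The invariances of $E$ give $\int\cR\nabla w=0$ and $\int\cR\Lambda w=0$. With~\eqref{dens} we obtain
\begin{equation}\label{virial}
\mathcal X'=-\int e\nabla w-\int y\,w_t\cR,\qquad\cV'=-\int e\Lambda w-\frac12\int|y|^2w_t\cR .
\end{equation}
In the quiet phase, both quantities thus change by at most $C\eta^{2a}(1+t-s)$ between times $s$ and $t$. Since $\|\varepsilon\|\le C\eta^a$, H\"older's inequality gives, for $i=1,2$,
\begin{equation}\label{moments}
\int_{B(\xi,1)}|y-\xi|^i\,|\cE(w)-\cE(W_{\lambda,\xi})|\le C\eta^{2a}+C\eta^{a+i}\log(1/\eta).
\end{equation}
The bound with $i=2$ also holds for $\int_{B(\xi,1)}|w^2-W_{\lambda,\xi}^2|$.

By symmetry, $\mathcal X-E_0\xi$ obeys the bound~\eqref{moments} with $i=1$. We sum the displacements over the present and all earlier stages, which form a geometric series. In the quiet phase this gives
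\begin{equation}\label{pos}
|\xi-x|=o(\eta)\quad\text{if }N\ge4,\qquad|\xi-x|=O(\eta)\quad\text{if }N=3 .
\end{equation}
Together with Lemma~\ref{one}~(ii), this improves the bound for $\xi$.

It remains to improve~(C2) and the bounds for $\lambda$. If this is impossible, it fails for a sequence of controlled solutions with $\eta\to0$. We work in the units of the stage concerned and translate the point concerned to the origin. Passing to subsequences, we may assume that the sets $X_{n+m}$ converge locally, and that either $n=D$ always or $n<D$ always. By Lemma~\ref{one}~(ii), we reach a contradiction if we show that, in the limit,
\begin{equation}\label{goal}
\begin{gathered}
3K^{-4}\le\lambda/\eta\le H/3\quad\text{in the quiet phases, and}\\
\text{no driver is quiet beyond time }T/2 .
\end{gathered}
\end{equation}
The limits of $\lambda/\eta$ will be continuous, also across a change of stage. So this covers a quiet phase which ends at, or just before, the beginning of the stage.

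In both cases we use the following identity. If $\phi$ has compact support and $\phi=Q|y|^{-2a}+g$ with $g$ smooth, then
\begin{equation}\label{poh}
\int_{\{y\ne0\}}\Delta\phi\,\Lambda\phi=2a^2|\mathbb S^{N-1}|\,Qg(0).
\end{equation}
To see this, integrate $\Delta\phi\,\Lambda\phi=\operatorname{div}(\Lambda\phi\nabla\phi-\frac y2|\nabla\phi|^2)$ outside a small ball. If $N=3$, the identity extends by density to $g\in H^2_\loc$.

\subsection{The scales in the case $N\ge4$}
In the quiet phase,
\begin{equation}\label{Vlam}
\cV=\eta^{2a}T_\eta\bigl(c_N(\lambda/\eta)^2+o(1)\bigr),\qquad c_N>0 .
\end{equation}
Indeed, by \eqref{moments} and~\eqref{pos} we may replace $w$ by $W_{\lambda,0}$ and integrate over $B_1$. If $N\ge5$, the result is $\lambda^2\cV(W)+o(\eta^2)$. Here $\cV(W)=\frac12\|\Lambda W\|^2_{L^2}$, as one sees by applying~\eqref{virial} to $W_{t,0}$, for which $\cR=0$. If $N=4$, the integrand of $\cV(W)$ is asymptotic to $32|y|^{-4}$, which produces the logarithm.

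We use the slow time $\sigma=t/T_\eta\in[K^{2a-3},K^{2a-1}]$. By \eqref{virial} and~\eqref{Vlam}, along a subsequence each $(\lambda_x/\eta)^2$ converges uniformly on its quiet phase to a Lipschitz function $b_x(\sigma)$. We put $b_x=0$ after that phase.

Let $\sigma$ be interior to the limiting quiet phase of $x$, and distinct from the endpoints of all other quiet phases. By Section~\ref{sField} and Lemma~\ref{one}, $\eta^{-a}u(\sigma T_\eta+s,y)$ converges to the function
\[
h(y)=c_N\sum_{x'}b_{x'}(\sigma)^{a/2}|y-x'|^{-2a},
\]
which does not depend on $s$. By~\eqref{ereg} and parabolic regularity, the convergence holds with the first derivatives in $s$ and $y$, locally on $0<|y-x|<\frac12$.

We integrate the second identity in~\eqref{virial} over $0\le s\le1$ and divide by $\eta^{2a}$. The last term tends to $0$. Indeed, the region $|y-x|<\rho$ contributes $O(\rho^2)$ by Lemma~\ref{one}~(i), and elsewhere $\eta^{-a}w_t\to0$. Since $\eta^{-a}e\to-\Delta(\chi h)$ away from $x$, the limit of the other term is given by~\eqref{poh}. We now integrate in $\sigma$, using dominated convergence and~\eqref{Vlam}. This gives, on the quiet phase of $x$,
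\begin{equation}\label{ode}
b_x'=c_N\,b_x^{a/2}\sum_{x'\ne x}b_{x'}^{a/2}|x-x'|^{-2a},\qquad c_N>0 .
\end{equation}

In particular $b_x$ is nondecreasing. At the beginning of the stage $K^{-2}\le b_x\le100K^{-2}$. This is clear if $n=D$. Otherwise the upper bound is~(C1), and the lower bound follows from~\eqref{ode} in the preceding stage, since the driver of $x$ died with its clock at least $1$.

By~\eqref{far}, the points other than the partner of $x$ contribute at most $C_NK^{-2a}$ to the sum in~\eqref{ode}. A quiet partner contributes at least $K^{-a}$. Let $b_1$ and $b_2$ correspond to a survivor and its driver. While both are quiet,
\[
c_N(b_1b_2)^{a/2}\le b_i'\le1.1\,c_N(b_1b_2)^{a/2}\qquad(i=1,2).
\]
During this time $b_1\le4$ by~(C4), and hence $b_2\le5$. Since $a\ge1$, the function $b=\min\{b_1,b_2\}$ satisfies $b'\ge c_NK^{2-2a}b$. So the driver is quiet for a slow time at most $C_NK^{2a-2}\log K$, which is much less than $K^{2a-1}$. Afterwards $b_1'\le C_NK^{-2a}$, so that $b_1\le4+C_N/K\le5$. In stage $0$ there is only one point, and $b_0$ is constant. This proves~\eqref{goal}.

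\subsection{The scales in the case $N=3$}
Here $T$ does not depend on $\eta$. In the quiet phase, the mean of $w/\sqrt{3\eta}$ over $B(x,\rho)$ is
\[
\tfrac3{2\rho}\sqrt{\lambda/\eta}+O(\rho^{-1/2})+o(1).
\]
By Lemma~\ref{one}~(i), it changes by at most $C\rho^{-3/2}|t-s|^{1/2}$ between times $s$ and $t$. Hence, along a subsequence, $\sqrt{\lambda_x/\eta}$ converges uniformly on the quiet phase to a continuous positive function $Q_x$. We put $Q_x=0$ afterwards. By Section~\ref{sField}, $u/\sqrt{3\eta}$ converges to a function $h\ge0$ with
\[
h_t-\Delta h=4\pi\sum_{x'}Q_{x'}\delta_{x'} .
\]
At the beginning $t_-=T/K^2$ of the stage,
\begin{equation}\label{hinit}
h(t_-,y)\le C_NH^{1/2}\sum_{m\ge1}K^{-m/2}\sum_{x'\in X_{n+m}}|y-x'|^{-1}.
\end{equation}

On the quiet phase of $x$, the functions $\cR/\sqrt{3\eta}$ are bounded in $L^2$ of space and time. Their weak limit is $\Delta(\chi h)+4\pi Q_x\delta_x$. Thus, near $x$, $h=Q_x|y-x|^{-1}+g$ with $g\in L^2_tH^2_y$. The functions $((y-\xi)\cdot\nabla w+aw)/\sqrt{3\eta}$ converge strongly in $L^2$ to $\Lambda(\chi h)$. Indeed, they converge locally uniformly away from $x$, and their norm on $B(x,\rho)$ is $O(\rho^{1/2})$. As they are orthogonal to $\cR$ at each time, \eqref{poh} gives $g(t,x)=0$ for almost every $t$.

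Let $\phi(t,r)$ be $r$ times the mean of $h(t)$ over the sphere $|y-x|=r$. Then $\phi(t,0)=Q_x(t)$ and $\phi_r(t,0)=0$, and
\[
\phi_t-\phi_{rr}=\sum_{x'\ne x}\frac{Q_{x'}}{|x-x'|}\,\delta_{r=|x-x'|}.
\]
We solve this Neumann problem. With $\Gamma(r,t)=(r\sqrt{\pi t})^{-1}e^{-r^2/4t}$, we find
\begin{equation}\label{volt}
\begin{split}
Q_x(t)={}&\frac1{4\pi}\int\Gamma(|y-x|,t-t_-)h(t_-,y)\,dy\\
&+\sum_{x'\ne x}\int_{t_-}^t\Gamma(|x-x'|,t-s)Q_{x'}(s)\,ds .
\end{split}
\end{equation}
By Newton's theorem,
\[
\frac1{4\pi}\int\Gamma(|y-x|,t)|y-x'|^{-1}dy\le\min\Bigl\{1,\frac{2\sqrt t}{|x-x'|}\Bigr\}.
\]
So the first term in~\eqref{volt} is at most $C_NK^{-1/4}$, by \eqref{hinit} and~\eqref{far}. The points other than the partner $\bar x$ of $x$ contribute $O(e^{-K})$ to the sum. Therefore
\begin{equation}\label{pair}
Q_x(t)=F_x(t)+\int_{t_-}^t\Gamma(1,t-s)Q_{\bar x}(s)\,ds,\qquad0\le F_x\le\tfrac12 ,
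\end{equation}
and we note that $\Gamma(1,\cdot)\le\frac12$. In stage $0$ the integral is absent.

We claim that $Q_x\ge2K^{-2}$ on the quiet phase. If $n=D$, then $h(t_-)\ge K^{-1/2}|y-x|^{-1}$ on $B(x,\frac1{16})$, and \eqref{volt} gives $Q_x\ge c_NK^{-1/2}T^{-1/2}$. If $n<D$, we use the units of the preceding stage. There $Q_x$ reached the value $1$, by~(C4). By~\eqref{pair}, its driver had $\int Q\,ds\ge1$, and by~(C2) it died before $\frac34T$. We start~\eqref{volt} at the beginning of that stage and keep only the term of this driver. We obtain $Q_x\ge c_NK^{-1}T^{-1/2}$ for $T\le t\le K^2T$. In the present units this reads $Q_x\ge c_NK^{-3/2}T^{-1/2}$. As $T=K^{1/10}$, the claim follows.

Let $Q_1$ and $Q_2$ correspond to a survivor and its driver. While the driver is quiet, $Q_1\le\sqrt2$ by~(C4). Hence \eqref{pair} gives first $Q_2\le T$, and then $Q_1\le T^2$ throughout the stage. Thus $4K^{-4}\le\lambda/\eta\le K^{2/5}\le H/3$ in the limit.

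Finally, fix an absolute constant $S$ with $\int_1^S\Gamma(1,s)\,ds\ge2$. While both bubbles are quiet, $Q=\min\{Q_1,Q_2\}$ satisfies $Q(t)\ge2\min_{[t-S,t-1]}Q$ for $t\ge t_-+S$. Therefore $Q(t)\ge K^{-2}2^{(t-t_-)/S}$. So the driver is quiet for a time at most $C_N\log K$, which is much less than $T$. This proves~\eqref{goal}, and completes the proof of Proposition~\ref{apriori}.

\appendix

\section{Nonexistence and uniqueness for $q\ge\alpha+2$}\label{sNon}

\begin{proposition}\label{nonexist}
Let $\alpha>0$ and $\alpha+2\le q<\frac{N\alpha}2$.
\begin{enumerate}[{\rm (i)}]
\item Let $a<\beta<\min\{\frac Nq,\frac{N-2}2\}$, and let $u_0=|x|^{-\beta}\zeta$, where $\zeta\in C_c^\infty$ equals $1$ near $0$. Then $u_0\in L^q$, and \eqref{NLH} has no solution.
\item If $u_0=0$, the only solution of~\eqref{NLH} is $u=0$.
\end{enumerate}
\end{proposition}

The assumption implies $(N-2)\alpha>4$, so the interval for $\beta$ is not empty.

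\begin{proof}
Let $G_\tau$ be the heat kernel at time $\tau$, and let
\[
\cW_\tau(\phi)=\tau^{a+1}\int\Bigl(\frac12|\nabla\phi|^2-\frac{|\phi|^{p+1}}{p+1}+\frac{\phi^2}{2\alpha\tau}\Bigr)G_\tau .
\]
Let $u$ be a solution on $[0,T)$, and let $0<\tau<T$. By the monotonicity formula of Giga and Kohn~\cite{GK}, $\cW_{\tau-t}(u(t))$ is nonincreasing on $(0,\tau)$. It is constant only if $(\tau-t)^{a/2}u(t,\sqrt{\tau-t}\,y)$ is independent of $t$. It tends to $0$ as $t\uparrow\tau$, since $u$ and $\nabla u$ are bounded near time $\tau$. Hence $\cW_\tau(u(t))\ge0$ whenever $t>0$ and $t+\tau<T$.

In both cases $\nabla u_0\in L^2$. We claim that
\begin{equation}\label{lsc}
\liminf_{t\downarrow0}\cW_\tau(u(t))\le\cW_\tau(u_0).
\end{equation}
Let $v=u-u_0$, and let $X(t)$ and $X_0$ be the norms of $\nabla u(t)$ and $\nabla u_0$ in $L^2(G_\tau dx)$. Since $v\to0$ in $L^q$ and $q\ge p+1$, we have as $t\downarrow0$
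\begin{align*}
\frac d{dt}\int v^2G_\tau&=\int\Bigl(-2\nabla u\cdot\nabla v+\frac v\tau\,x\cdot\nabla u+2f(u)v\Bigr)G_\tau\\
&\le-2X(X-X_0)+o(1)(1+X).
\end{align*}
If $\liminf X>X_0$, this derivative is negative near $0$. That is impossible, since $\int v^2G_\tau\to0$. The other terms of $\cW_\tau$ are continuous on $L^q$, so \eqref{lsc} holds.

In case~(i), it follows that $\cW_\tau(u_0)\ge0$. But
\[
\cW_\tau(u_0)\le C\tau^{a-\beta}-c\,\tau^{(a-\beta)(p+1)/2},
\]
which is negative for small $\tau$. This is a contradiction.

In case~(ii), \eqref{lsc} gives $t_i\downarrow0$ with $\cW_\tau(u(t_i))\to0$. For $t_i<t<\tau$ we have $0\le\cW_{\tau+t_i-t}(u(t))\le\cW_\tau(u(t_i))$. Hence $\cW_{\tau-t}(u(t))=0$ on $(0,\tau)$, and so $(\tau-t)^{a/2}u(t,\sqrt{\tau-t}\,y)$ is independent of $t$. Letting $t\uparrow\tau$, we see that it vanishes. Thus $u=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. {\bf 100} (1991), 18--24.

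\bibitem{BC} H. Brezis and T. Cazenave, A nonlinear heat equation with singular initial data, J. Anal. Math. {\bf 68} (1996), 277--304.

\bibitem{CDNW1} T. Cazenave, F. Dickstein, I. Naumkin and F. B. Weissler, Sign-changing self-similar solutions of the nonlinear heat equation with positive initial value, Amer. J. Math. {\bf 142} (2020), 1439--1495.

\bibitem{CDNW2} T. Cazenave, F. Dickstein, I. Naumkin and F. B. Weissler, Perturbations of self-similar solutions, Dyn. Partial Differ. Equ. {\bf 16} (2019), 151--183.

\bibitem{CDP} A. Cheskidov, M. Dai and S. Palasek, Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations, arXiv:2511.09556.

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. {\bf 352} (2017), 215--285.

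\bibitem{CDM} C. Cort\'azar, M. del Pino and M. Musso, Green's function and infinite-time bubbling in the critical nonlinear heat equation, J. Eur. Math. Soc. {\bf 22} (2020), 283--344.

\bibitem{DMW} M. del Pino, M. Musso and J. Wei, Infinite-time blow-up for the 3-dimensional energy-critical heat equation, Anal. PDE {\bf 13} (2020), 215--274.

\bibitem{GK} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, Comm. Pure Appl. Math. {\bf 38} (1985), 297--319.

\bibitem{GHLL} I. Glogi\'c, M. Hofmanov\'a, T. Lange and E. Luongo, Non-uniqueness of mild solutions to supercritical heat equations, arXiv:2501.17032.

\bibitem{HW} A. Haraux and F. B. Weissler, Non-uniqueness for a semilinear initial value problem, Indiana Univ. Math. J. {\bf 31} (1982), 167--189.

\bibitem{KM} K. Kim and F. Merle, Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation, arXiv:2601.12517.

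\bibitem{PS} L. E. Payne and D. H. Sattinger, Saddle points and instability of nonlinear hyperbolic equations, Israel J. Math. {\bf 22} (1975), 273--303.

\bibitem{PTW} L. A. Peletier, D. Terman and F. B. Weissler, On the equation $\Delta u+\frac12x\cdot\nabla u+f(u)=0$, Arch. Rational Mech. Anal. {\bf 94} (1986), 83--99.

\bibitem{QS} P. Quittner and P. Souplet, {\it Superlinear parabolic problems}, second edition, Birkh\"auser, Cham, 2019.

\bibitem{T} B. T. Torebek, Nonuniqueness and failure of positivity preservation for doubly critical semilinear heat equations, arXiv:2610.40315.

\bibitem{W80} F. B. Weissler, Local existence and nonexistence for semilinear parabolic equations in $L^p$, Indiana Univ. Math. J. {\bf 29} (1980), 79--102.

\bibitem{W81} F. B. Weissler, Existence and non-existence of global solutions for a semilinear heat equation, Israel J. Math. {\bf 38} (1981), 29--40.

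\end{thebibliography}
\end{document}
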